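\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\M}{\mathbf{M}}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{The Entropy Conjecture in Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the topological entropy of every continuous self-map of a closed manifold of nonpositive sectional curvature is at least the logarithm of its spectral radius on real homology. This settles Katok's entropy conjecture for these manifolds. The inequality also holds on compact locally CAT(0) spaces, on closed manifolds without focal points and on all finite aspherical complexes with combable fundamental group. On such complexes, the entropy also bounds the growth of the fixed point indices of the iterates.
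\end{abstract}


\section{Introduction}

In \cite{shub}, Shub asked which hypotheses on a compact manifold $Y$ and on a map $f\colon Y\to Y$ guarantee that
\begin{equation}\label{eq:EC}
  h(f)\geq \log\spr\bigl(f_*\colon H_j(Y;\R)\to H_j(Y;\R)\bigr)
  \qquad\text{for all } j,
\end{equation}
where $h$ is the topological entropy and $\spr$ is the spectral radius. Yomdin \cite{yomdin} proved \eqref{eq:EC} for $C^\infty$ maps, and a $C^1$ counterexample is given in the recent preprint \cite{openai}. For continuous maps, the case $j=1$ is a theorem of Manning \cite{manning}. The case $j=2$ already fails on the Riemann sphere, where $z\mapsto 2z^2/|z|$ has degree two and zero entropy.

Katok \cite{katok} conjectured that \eqref{eq:EC} holds for every continuous map when the universal cover of $Y$ is homeomorphic to a Euclidean space. This was proved for tori by Misiurewicz and Przytycki \cite{mip}. Marzantowicz and Przytycki \cite{mp1,mp2} proved it for nilmanifolds and then for aspherical manifolds with virtually nilpotent fundamental group, and they raised the same question for finite aspherical complexes. In negative curvature the conjecture reduces to Manning's theorem, because the simplicial seminorm, which no map increases, is a norm in degrees $j\geq2$ (see \cite{gromov:volume}). As far as we know, the case of nonpositive curvature has remained open. Neither of the two methods covers it. There is in general no affine map in the homotopy class of $f$ with which to compare $f$, and the simplicial seminorm vanishes on the classes carried by tori.

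Here we prove \eqref{eq:EC} for every continuous self-map of every closed manifold of nonpositive sectional curvature (Theorem \ref{thm:npc}). No assumption is made on the dimension, on the rank or on the map. We prove it, more generally, for every compact, locally contractible, aspherical metric space whose fundamental group is combable, in the sense of Definition \ref{def:combing} (Corollary \ref{cor:aspherical}). This includes all compact locally CAT(0) spaces and all finite aspherical complexes with automatic fundamental group. Without asphericity, the entropy still bounds the action on $H_2(\pi_1Y;\R)$ when $\pi_1Y$ is combable (Theorem \ref{thm:main}). For finite aspherical complexes with combable fundamental group, we also strengthen Ivanov's inequality \cite{ivanov} between entropy and Nielsen numbers (Corollary \ref{cor:index}).

Entropy controls how many unit balls are needed to cover the image of a chain in the universal cover. It does not control the multiplicity of this image, and this is the difficulty. We overcome it by reducing everything to large flat pieces, on which the multiplicity is one. The estimate so obtained has a leading constant that does not depend on $f$ and, as in Yomdin's proof, the constant disappears when we pass to iterates.

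Several of our tools come from the theory of filling inequalities. Cutting a cycle along balls and coning, by induction on the dimension, goes back to Gromov \cite{gromov:filling}, and cones along combings are used in \cite[Chapter 10]{epstein}. Wenger \cite{wenger} related fillings to the normed spaces which appear as rescaled limits. Peteranderl \cite{peteranderl} deforms a chain at one large scale and refills the resulting cells, in CAT(0) spaces of finite asymptotic Nagata dimension, to obtain linear isoperimetric inequalities. See \cite{cocompact} for such inequalities in cocompact CAT(0) spaces. We prove all the filling statements that we need.

The sections follow the increasing generality of the chains under study. Section \ref{sec:prelim} fixes the notation and relates entropy to covering numbers. In Section \ref{sec:flat}, we estimate the image of a large cube when this image is almost flat. In Section \ref{sec:lipschitz}, metric differentiation extends the estimate to all large Lipschitz cubes. In Section \ref{sec:combable}, we deform arbitrary chains in a combable group into such cubes and deduce the entropy inequality. Section \ref{sec:npc} applies it to nonpositive curvature, and Section \ref{sec:general} discusses the hypotheses.


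\section{Preliminaries}\label{sec:prelim}

Throughout the paper, $Y$ is a compact, locally contractible, geodesic metric space. Every compact, connected, locally contractible metrizable space has a compatible geodesic metric \cite{bing}, so the choice of such a metric is no restriction. Let $(X,d_X)$ be the universal cover, with the lifted length metric, let $\Gamma=\pi_1Y$ be the deck group, and fix $o\in X$. The space $X$ is proper. By the \v{S}varc--Milnor lemma \cite[I.8.19]{bh}, the group $\Gamma$ is finitely generated and, for a fixed word metric $d$, there is $c_0\geq1$ such that
\begin{equation}\label{eq:qi}
  d_X(go,g'o)\leq c_0\,d(g,g'),
  \qquad
  d(g,g')\leq c_0\,d_X(go,g'o)+c_0 .
\end{equation}
All balls are closed. On $\R^j$ and $\Z^j$ we use the maximum norm $|\cdot|$.

Given a continuous map $f\colon Y\to Y$, we choose a lift $\widetilde f\colon X\to X$ and denote by $\phi$ the endomorphism of $\Gamma$ such that $\widetilde f(gx)=\phi(g)\widetilde f(x)$. Any map satisfying this identity is called \emph{$\phi$-equivariant}. The map $\widetilde f$ is uniformly continuous and $\phi$ is Lipschitz.

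\begin{definition}[Covering number]
We denote by $N(f)$ the least integer such that the image under $\widetilde f$ of every unit ball of $X$ can be covered by $N(f)$ unit balls.
\end{definition}

This number is finite, by cocompactness, and does not depend on the lift. Entropy enters our proof only through the next lemma, which is the lifting argument of Manning \cite{manning} and Bowen \cite{bowen}.

\begin{lemma}\label{lem:entropy}
We have $\limsup_{m\to\infty}\frac1m\log N(f^m)\leq h(f)$.
\end{lemma}

\begin{proof}
Take $\eta\in(0,1)$ such that $d_X(x,gx)\geq\eta$ for all $x\in X$ and $g\neq1$. Take $\eps\in(0,\eta/2)$ such that $d_X(x,y)\leq\eps$ implies $d_X(\widetilde fx,\widetilde fy)<\eta/2$. Let $Z_m\subset Y$ be a smallest set such that every orbit stays within $\eps$ of the orbit of some point of $Z_m$ at the times $0,\dots,m$. By the definition of entropy, $\limsup\frac1m\log\#Z_m\leq h(f)$.

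Given $x\in X$, choose such a point of $Z_m$ for the projection of $x$, and a lift $y$ of it with $d_X(x,y)\leq\eps$. Suppose that $d_X(\widetilde f^ix,\widetilde f^iy)\leq\eps$ and $i<m$. Then $\widetilde f^{i+1}x$ is at distance less than $\eta/2$ from $\widetilde f^{i+1}y$, and at distance at most $\eps$ from some $g\widetilde f^{i+1}y$. This forces $g=1$. By induction, $d_X(\widetilde f^mx,\widetilde f^my)\leq\eps$. If $n_0$ bounds the number of points of a $\Gamma$-orbit in a ball of radius $2$, it follows that $N(f^m)\leq n_0\,\#Z_m$.
\end{proof}

We will use the following differentiation theorem, which is Theorem 2 of \cite{kirchheim}.

\begin{proposition}[Kirchheim]\label{prop:kirchheim}
Let $\rho$ be a pseudometric on $[0,1]^j$ such that $\rho(y,z)\leq L|y-z|$ for some $L$. For almost every $x$ there is a seminorm $s$ on $\R^j$ such that
\[
  \rho(y,z)=s(y-z)+o(|y-x|+|z-x|)\qquad\text{as } y,z\to x.
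\]
\end{proposition}

Our chains are discrete and cubical. A \emph{$j$-cube} in a set $Z$ is any map $\sigma\colon\{0,1\}^j\to Z$. Its values are its \emph{vertices}, and $\sigma(0)$ is its \emph{base}. It is \emph{degenerate} if it is independent of some coordinate. Let $C_j(Z)$ be the free abelian group on the $j$-cubes modulo the degenerate ones, with
\[
  \partial\sigma=\sum_{i=1}^j(-1)^{i-1}\bigl(\sigma|_{\xi_i=1}-\sigma|_{\xi_i=0}\bigr).
\]
In degree zero we have $\partial=0$, but we call a $0$-chain a \emph{cycle} only if the sum of its coefficients vanishes. A map of sets induces a chain map, denoted by the same letter. Given two maps $p,q\colon Z\to Z'$, let $\Pi_{p,q}\sigma$ be the cube with $(0,\xi)\mapsto p\sigma(\xi)$ and $(1,\xi)\mapsto q\sigma(\xi)$. Then
\begin{equation}\label{eq:prism}
  \partial\,\Pi_{p,q}+\Pi_{p,q}\,\partial=q-p .
\end{equation}
A constant map annihilates all cycles, so every cycle is a boundary. Hence $C_*(\Gamma)$ is a free resolution of $\Z$ over $\Z\Gamma$. We recall that an augmentation-preserving equivariant chain map between two free resolutions always exists and is unique up to equivariant chain homotopy \cite[I.7.4]{brown}. The same is true for $\phi$-equivariant maps.

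Let $Z$ be a metric space, and let $c=\sum n_\sigma\sigma$ be a $j$-chain, written in the basis of nondegenerate cubes. We put
\[
  \norm c=\sum|n_\sigma|,
  \qquad
  \M(c)=\sum|n_\sigma|(\diam\sigma)^j,
\]
with $\M(c)=\norm c$ if $j=0$. The \emph{mesh} of $c$ is the largest diameter of its cubes, and its \emph{support} is the set of their vertices. Note that $\norm{\partial c}\leq2j\norm c$, and that $\M(pc)\leq L^j\M(c)$ if $p$ is $L$-Lipschitz. For a cycle $z$ in $\Gamma$, we put
\[
  \Fill(z)=\min\{\M(w):\partial w=z\}.
\]
This function is subadditive.

\begin{definition}[Combable group]\label{def:combing}
The group $\Gamma$ is \emph{combable} if there are an integer $\kappa\geq1$ and a map $\gamma\colon\Gamma\times\{0,1,2,\dots\}\to\Gamma$ such that $\gamma(y,0)=1$, $\gamma(y,t)=y$ for $t\geq\kappa\,d(1,y)$, and
\[
  d\bigl(\gamma(y,t),\gamma(y',t')\bigr)\leq\kappa\bigl(d(y,y')+|t-t'|\bigr).
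\]
\end{definition}

Thus our combings are synchronous and have linear length. Some authors omit the second condition. Automatic groups \cite[Section 3.6]{epstein} and semihyperbolic groups \cite{ab} are combable in this sense.

For the rest of this section, assume that $\Gamma$ is combable. For $x\in\Gamma$ and an integer $\ell\geq1$, define
\[
  \gamma_{x,t}(y)=x\,\gamma(x^{-1}y,t),
  \qquad
  \Cone_{x,\ell}=\sum_{t=0}^{\ell-1}\Pi_{\gamma_{x,t},\gamma_{x,t+1}} .
\]
The map $\gamma_{x,0}$ is constant. The map $\gamma_{x,\ell}$ is $\kappa$-Lipschitz and is the identity on $B(x,\ell/\kappa)$. The next lemma is immediate from these facts, Definition \ref{def:combing} and \eqref{eq:prism}.

\begin{lemma}\label{lem:cone}
For every chain $c$, the chains $\gamma_{x,\ell}c$ and $\Cone_{x,\ell}c$ are supported in $B(x,\kappa\ell)$, and
\[
  \norm{\Cone_{x,\ell}c}\leq\ell\norm c,
  \qquad
  \mesh(\Cone_{x,\ell}c)\leq\kappa(\mesh c+1).
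\]
For every cycle $z$, we have $\partial\Cone_{x,\ell}z=\gamma_{x,\ell}z$. In particular, a cycle $z$ supported in $B(x,r)$, where $r\geq1$ is an integer, is the boundary of $\Cone_{x,\kappa r}z$.
\end{lemma}

Cones allow us to subdivide large cubes.

\begin{lemma}\label{lem:subdivision}
There are integers $1=a_0\leq a_1\leq\cdots$ and an equivariant chain map $S\colon C_*(\Gamma)\to C_*(\Gamma)$, equal to the identity in degree zero, such that every $j$-chain $c$ satisfies
\[
  \mesh(Sc)\leq a_j,
  \qquad
  \norm{Sc}\leq a_j\M(c).
\]
\end{lemma}

\begin{proof}
We argue by induction on $j$, requiring also that $S\sigma$ be supported in $B(\sigma(0),a_j\diam\sigma)$. Let $\sigma$ be a nondegenerate $j$-cube with base $1$ and diameter $D\geq1$. The cycle $S\partial\sigma$ has mesh at most $a_{j-1}$ and norm at most $2ja_{j-1}D^{j-1}$. It is supported in $B(1,r)$, where $r=(1+a_{j-1})D$. Put $S\sigma=\Cone_{1,\kappa r}S\partial\sigma$ and extend equivariantly. By Lemma \ref{lem:cone}, we may take $a_j=2j\kappa^2a_{j-1}(1+a_{j-1})$.
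\end{proof}

Finally, we introduce the pieces into which chains will be deformed. Let $I_q=\{0,\dots,q\}^j$, and let $[I_q]\in C_j(\Z^j)$ be the sum of the $q^j$ unit cubes $\xi\mapsto y+\xi$ contained in $I_q$. For $j\geq1$ we have $\norm{\partial[I_q]}=2jq^{j-1}$.

\begin{definition}[Block]
An \emph{$(R,\lambda)$-block} of dimension $j$ is a $\lambda$-Lipschitz map $u\colon I_R\to\Gamma$. We use the same name for the chain $[u]=u[I_R]$. Blocks of dimension zero are points.
\end{definition}

Such a chain has mesh at most $\lambda$ and norm at most $R^j$. If $R$ divides $\ell$, then $\Cone_{x,\ell}[u]$ is the sum of the $\ell/R$ blocks
\begin{equation}\label{eq:coneblock}
  (t,y)\mapsto\gamma_{x,iR+t}(u(y)),\qquad 0\leq i<\ell/R .
\end{equation}
These are $(R,\kappa(\lambda+1))$-blocks of dimension $j+1$.


\section{The Flat Case}\label{sec:flat}

In this section and in the next one, we fix $j\geq1$ and $\lambda\geq1$, and we assume that $X$ is $(j-1)$-connected. Combability is not needed. Given $f$, let $L\geq1$ be such that $\phi u$ is $L$-Lipschitz whenever $u$ is $\lambda$-Lipschitz. To an $(R,\lambda)$-block $u$ of dimension $j$ we attach a number and a pseudometric on $[0,1]^j$:
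\[
  \theta(u)=\frac{\Fill(\phi\,\partial[u])}{R^j},
  \qquad
  \rho_u(x,y)=\frac{d\bigl(\phi u\lfloor Rx\rfloor,\phi u\lfloor Ry\rfloor\bigr)}{R}.
\]
Integer parts are taken coordinatewise. The filling $\phi[u]$ shows that $\theta(u)\leq L^j$. Our aim is to replace $L^j$ by a fixed multiple of $N(f)$.

\begin{definition}[Flat sequence]
A sequence of $(R_n,\lambda)$-blocks $u_n$ is \emph{flat}, with seminorm $s$, if the $R_n$ are powers of two tending to infinity and $\rho_{u_n}(x,y)\to s(x-y)$ uniformly.
\end{definition}

When dealing with a flat sequence, we write $R=R_n$, $u=u_n$ and $\psi=\phi u_n$. Then, uniformly in $y,y'\in I_R$,
\begin{equation}\label{eq:flat}
  d(\psi y,\psi y')=s(y-y')+o(R).
\end{equation}
For a matrix $V$ with columns $v_1,\dots,v_j\in\R^j$, we write $s(V)=\max_is(v_i)$.

\subsection{Volume}

A degree argument shows that the covering number bounds the volume element of $s$.

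\begin{lemma}\label{lem:volume}
There is a constant $A_1$, independent of $f$, with the following property. If $s$ is the seminorm of a flat sequence, then some nonsingular integer matrix $V$ satisfies
\[
  s(V)^j<A_1N(f)\,|\det V| .
\]
\end{lemma}

\begin{proof}
We first realize blocks as continuous maps. To each cube $\sigma$ in $\Gamma$ of dimension $i\leq j$, degenerate or not, assign a continuous map $[0,1]^i\to X$ extending $\xi\mapsto\sigma(\xi)o$, equivariantly and compatibly with faces. This is possible by induction on $i$, since $\Gamma$ acts freely on cubes and $X$ is $(j-1)$-connected. There are finitely many orbits of such cubes of diameter at most $\lambda$. So every $(R,\lambda)$-block $u$ yields a continuous map $U\colon[0,R]^j\to X$ which sends each unit cube $y+[0,1]^j$ of the grid into $B(u(y)o,r_\lambda)$, where $r_\lambda$ depends neither on $u$ nor on $R$. Let $n_\lambda$ unit balls suffice to cover $B(o,r_\lambda)$, and put $A_1=2n_\lambda(2c_0)^j$.

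The required inequality is an open condition on $V$ and is invariant under scaling, so it is enough to find a real matrix $V$. If $s$ is not a norm, choose a basis with $s(v_1)=0$ and multiply $v_1$ by a large number. If $s$ is a norm, choose $V$ maximizing $|\det V|$ subject to $s(V)\leq1$. By Cramer's rule, $|V^{-1}y|\leq s(y)$ for all $y$. It remains to bound $1/|\det V|$.

Define $p=(p_1,\dots,p_j)\colon X\to\R^j$ by
\[
  p_i(x)=\min_{y\in I_R}\Bigl((V^{-1}y)_i+c_0\,d_X\bigl(x,\psi(y)o\bigr)\Bigr).
\]
This map is $c_0$-Lipschitz. For $y'\in I_R$, the choice $y=y'$ gives $p_i(\psi(y')o)\leq(V^{-1}y')_i$. By \eqref{eq:qi} and \eqref{eq:flat}, every term in the minimum is at least
\[
  (V^{-1}y)_i+s(y'-y)-o(R)\geq(V^{-1}y')_i-o(R).
\]
Hence $p(\psi(y')o)=V^{-1}y'+o(R)$, uniformly in $y'$.

Consider the continuous map $W=p\circ\widetilde f\circ U\colon[0,R]^j\to\R^j$. The map $\widetilde fU$ sends the unit cube at $y'$ into $\psi(y')\widetilde f(B(o,r_\lambda))$, which lies within a distance of $\psi(y')o$ that is independent of $n$. Therefore
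\[
  \eps_n:=\max_{y\in[0,R]^j}|VW(y)-y|=o(R).
\]
If $w\in[\eps_n,R-\eps_n]^j$, then $y\mapsto w+y-VW(y)$ maps $[0,R]^j$ into itself. By Brouwer's theorem, $w$ is in the image of $VW$. So the image of $W$ has volume at least $(R-2\eps_n)^j/|\det V|$ for large $n$.

On the other hand, the image of $\widetilde fU$ is covered by $R^jn_\lambda N(f)$ unit balls, and $p$ sends each of them into a cube of side $2c_0$. Comparing volumes and letting $n\to\infty$, we get $1\leq n_\lambda(2c_0)^jN(f)|\det V|$. Since $s(V)\leq1$, the lemma follows.
\end{proof}

\subsection{Filling}

We now fill the boundary of a flat block using a lattice adapted to $s$.

\begin{lemma}\label{lem:retile}
Let $(u_n)$ be a flat sequence with seminorm $s$, and let $V$ be a nonsingular integer matrix. Then
\[
  \limsup_{n\to\infty}\theta(u_n)\leq\frac{j^j\,s(V)^j}{|\det V|}.
\]
\end{lemma}

\begin{proof}
Let $G_*\subset C_*(\Z^j)$ be the subcomplex generated by the unit cubes $\xi\mapsto y+\xi$ and their faces. Let $G'_*$ be its image under $V$, and let $\Lambda=V\Z^j$. The complexes $G_*$ and $G'_*$ are the cellular chain complexes of two $\Lambda$-invariant tilings of $\R^j$. Like $C_*(\Z^j)$, they are free resolutions of $\Z$ over $\Z\Lambda$. So there are a $\Lambda$-equivariant homotopy equivalence $\alpha\colon G_*\to G'_*$ and a $\Lambda$-equivariant map $\beta\colon G_*\to C_{*+1}(\Z^j)$ such that
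\[
  c-\alpha c=\partial\beta c+\beta\partial c .
\]
There are finitely many $\Lambda$-orbits of cubes in $G_*$. Hence $\alpha$ and $\beta$ send each of these cubes to a chain of bounded norm, supported within a bounded distance of it.

The chain $T_q=\alpha[I_q]+\beta\partial[I_q]$ satisfies $\partial T_q=\partial[I_q]$. Since $\alpha$ induces an isomorphism on the top integral homology of the torus $\R^j/\Lambda$, it sends the locally finite sum of all $j$-cubes of $G_*$ to plus or minus the sum of all $j$-cubes of $G'_*$. So a $j$-cube of $G'_*$ far enough from the boundary of $[0,q]^j$ has coefficient $\pm1$ in $\alpha[I_q]$ if it lies inside, and $0$ if it lies outside. Consequently,
\begin{equation}\label{eq:Tq}
  T_q=\pm T'_q+T''_q,
  \qquad
  \norm{T''_q}\leq C_Vq^{j-1},
  \qquad
  \mesh T''_q\leq C_V,
\end{equation}
where $C_V$ does not depend on $q$, and $T'_q$ is the sum of the $j$-cubes of $G'_*$ contained in $[0,q]^j$. There are at most $q^j/|\det V|$ of them.

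Fix a power of two $q$ and, for large $n$, write $R=2^kq$. Extend $\psi$ to an $L$-Lipschitz map on $\Z^j$, by composing it with the coordinatewise retraction onto $I_R$. Denote by $m_i$ the multiplication by $2^i$ in $\Z^j$, and put $z_i=m_i\,\partial[I_{R/2^i}]$ for $0\leq i\leq k$.

For $i<k$, the rounding map $\omega_i(y)=2^{i+1}\lfloor y/2^{i+1}\rfloor$ sends $m_i[I_{R/2^i}]$ to $m_{i+1}[I_{R/2^{i+1}}]$. Indeed, a cube with base $2^iy$ becomes degenerate unless all the coordinates of $y$ are odd, and the remaining cubes go bijectively onto those of the coarser grid. By \eqref{eq:prism}, the chain $\Pi_{\mathrm{id},\omega_i}z_i$ has boundary $z_{i+1}-z_i$. It has norm at most $2j(R/2^i)^{j-1}$ and mesh at most $2^{i+1}$. Therefore
\[
  \Fill(\psi z_0-\psi z_k)
  \leq\sum_{i<k}2j(2L)^j\,2^iR^{j-1}
  \leq 2j(2L)^j\frac{R^j}{q}.
\]
Moreover, $\psi z_k$ is the boundary of $\psi m_kT_q$. The difference of two vertices of a cube of $G'_*$ has seminorm at most $j\,s(V)$. So \eqref{eq:flat} and \eqref{eq:Tq} give
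\[
  \Fill(\psi z_k)
  \leq\frac{q^j}{|\det V|}\Bigl(\frac Rq\,j\,s(V)+o(R)\Bigr)^j
  +C_Vq^{j-1}\Bigl(\frac Rq\,LC_V\Bigr)^j .
\]
Since $\psi z_0=\phi\,\partial[u]$, the lemma follows by adding these two estimates, dividing by $R^j$, and letting first $n\to\infty$ and then $q\to\infty$.
\end{proof}

With $A_0=j^jA_1$, the two lemmas give the following result.

\begin{proposition}\label{prop:flat}
There is a constant $A_0>0$, independent of $f$, such that $\limsup\theta(u_n)\leq A_0N(f)$ for every flat sequence $(u_n)$.
\end{proposition}


\section{The Lipschitz Case}\label{sec:lipschitz}

We now remove the flatness assumption. The point is that a sequence of blocks which are hard to fill contains a flat sequence of smaller blocks which are also hard to fill.

\begin{theorem}\label{thm:blocks}
Let $j\geq1$ and $\lambda\geq1$, and suppose that $X$ is $(j-1)$-connected. There is a constant $A_2$ such that, for every continuous $f\colon Y\to Y$, there is an integer $R\geq1$ for which all $(R,\lambda)$-blocks $u$ of dimension $j$ satisfy
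\[
  \Fill(\phi\,\partial[u])\leq A_2N(f)\,R^j .
\]
\end{theorem}

\begin{proof}
Let $A_2=3A_0$ and $N=N(f)$. If the statement fails for $f$, then for each $n$ there is a $(2^n,\lambda)$-block $u_n$ with $\theta(u_n)>3A_0N$. We have $\rho_{u_n}(x,y)\leq L(|x-y|+2^{-n})$. By the Arzel\`a--Ascoli argument, along a subsequence $\rho_{u_n}$ converges uniformly to a pseudometric $\rho$ with $\rho(x,y)\leq L|x-y|$.

Let $Q=x_Q+2^{-p}[0,1]^j$ be a dyadic subcube of $[0,1]^j$. For $n\geq p$, define the $(2^{n-p},\lambda)$-block $u_{n,Q}(y)=u_n(2^nx_Q+y)$. Then
\begin{equation}\label{eq:zoom}
  \rho_{u_{n,Q}}(y,z)=2^p\rho_{u_n}(x_Q+2^{-p}y,\;x_Q+2^{-p}z).
\end{equation}
Passing to a diagonal subsequence, we may assume that $\theta(u_{n,Q})$ converges to some $\theta(Q)\in[0,L^j]$ for every $Q$.

For fixed $p$, the chain $[u_n]$ is the sum of the chains $[u_{n,Q}]$. Since $\Fill$ is subadditive,
\[
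  3A_0N\leq\int_{[0,1]^j}\theta(Q_p(x))\,dx,
\]
where $Q_p(x)$ is the dyadic cube of side $2^{-p}$ containing $x$. The integrands are uniformly bounded, so Fatou's lemma shows that $\limsup_p\theta(Q_p(x))\geq3A_0N$ on a set of positive measure. Choose $x$ in this set at which the conclusion of Proposition \ref{prop:kirchheim} holds, with seminorm $s$.

For infinitely many $p$ we have $\theta(Q_p(x))>2A_0N$. For each of them, choose $n\geq2p$ in our subsequence so large that
\[
  \theta(u_{n,Q_p(x)})>2A_0N
  \qquad\text{and}\qquad
  2^p\sup|\rho_{u_n}-\rho|\leq1/p .
\]
By \eqref{eq:zoom} and Proposition \ref{prop:kirchheim}, the blocks $u_{n,Q_p(x)}$ form a flat sequence with seminorm $s$. This contradicts Proposition \ref{prop:flat}.
\end{proof}


\section{The Combable Case}\label{sec:combable}

In this section $\Gamma$ is combable. We first show that every chain can be deformed into large blocks, and then we apply Theorem \ref{thm:blocks} to each of them.

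\subsection{Deformation}

We begin by cutting a chain into pieces with small boundaries. The proof is a variant of the ball growing method of \cite{gromov:filling} and \cite{awerbuch}, in which the larger balls are removed first. It matters that the coefficients are integers.

\begin{lemma}\label{lem:cut}
Let $j\geq1$ and $r_0\geq a\geq1$ be integers, let $\delta\in(0,1)$, and put $C_1=24ja\,2^{1/\delta}$. Every nonzero $j$-chain $c$ in $\Gamma$ of mesh at most $a$ is a finite sum of chains $c_i$ of mesh at most $a$, with $\sum\norm{c_i}=\norm c$, such that the following holds. Each $c_i$ is supported in a ball $B(x_i,r_i)$ of integer radius, $r_0\leq r_i\leq3r_0\norm c^\delta$, and
\[
  \sum_ir_i\norm{\partial c_i}\leq C_1\norm c+3r_0\norm c^\delta\norm{\partial c}.
\]
\end{lemma}

\begin{proof}
Let $D=2^{1/\delta}$, $T=\lfloor\delta\log_2\norm c\rfloor$ and $t_l=2^lr_0$. Then $2^T\leq\norm c^\delta$ and $D^{T+1}>\norm c$. Given a chain $w$, denote by $w(x,t)$ the part of $w$ formed by the cubes with base in $B(x,t)$.

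We remove the pieces $c_1,c_2,\dots$ from a remainder $w$, initially equal to $c$, in stages $l=T,T-1,\dots,0$. During stage $l$ we will have
\begin{equation}\label{eq:stage}
  \norm{w(x,2t_l)}<D^{l+1}\qquad\text{for all } x .
\end{equation}
This holds for $l=T$. As long as there is a point $x_i$ with $\norm{w(x_i,t_l)}\geq D^l$, we proceed as follows. For an integer $t\in(t_l,2t_l]$, count, with multiplicity, the cubes of $w$ whose base has distance from $x_i$ in $(t-2a,t]$. Each cube is counted for at most $2a$ values of $t$. By \eqref{eq:stage}, for some $t$ the count $\nu_i$ is at most $2aD^{l+1}/t_l$. We remove $c_i=w(x_i,t)$ from $w$ and put $r_i=3t_l$. Then $c_i$ is supported in $B(x_i,r_i)$ and, as $\norm{c_i}\geq D^l$,
\begin{equation}\label{eq:nu}
  r_i\nu_i\leq6aD\norm{c_i}.
\end{equation}
When no such point is left, \eqref{eq:stage} holds for the next stage. After stage $0$ we have $\norm{w(x,r_0)}<1$ for all $x$, so $w=0$. Note that $3r_0\norm c^\delta\geq r_1\geq r_2\geq\cdots$.

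For a nondegenerate $(j-1)$-cube $\tau$, let $n_i(\tau)$ and $n(\tau)$ be its coefficients in $\partial c_i$ and in $\partial c$. If some $n_i(\tau)$ is nonzero, let $i(\tau)$ be the last index for which this happens. Since $n(\tau)=\sum_in_i(\tau)$ and the radii do not increase,
\[
  \sum_ir_i|n_i(\tau)|\leq r_1|n(\tau)|+2\sum_{i<i(\tau)}r_i|n_i(\tau)| .
\]
If $i<i(\tau)$, a cube of $c_i$ having $\tau$ as a face shares a vertex with a cube of a later piece. The two bases are within $2a$ of each other, so the first cube was counted in $\nu_i$. Hence, for fixed $i$, the sum of $|n_i(\tau)|$ over all $\tau$ with $i(\tau)>i$ is at most $2j\nu_i$. Summing over $\tau$, we obtain
\[
  \sum_ir_i\norm{\partial c_i}\leq r_1\norm{\partial c}+4j\sum_ir_i\nu_i,
\]
and \eqref{eq:nu} completes the proof.
\end{proof}

The next proposition plays the role of the deformation theorem of Federer and Fleming \cite{ff}. Its essential feature is that $C$ does not depend on the scale $R$.

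\begin{proposition}\label{prop:deform}
Let $j\geq0$ and $a\geq1$ be integers and let $\delta\in(0,1)$. There is $C\geq1$ such that, for every integer $R\geq1$ and every $\eps\in(0,1]$, there is $K\geq1$ with the following property. Every $j$-chain $c$ in $\Gamma$ of mesh at most $a$ can be written as
\[
  c=P+e+\partial b,
\]
where, with $\mu=\norm c+K\norm c^\delta\norm{\partial c}$,
\begin{enumerate}
  \item[(i)] $P$ is a signed sum of at most $C\mu/R^j$ $(R,C)$-blocks;
  \item[(ii)] $\norm e\leq\eps\mu$ and $\norm b\leq K\norm c^{1+\delta}$;
  \item[(iii)] $e$ and $b$ have mesh at most $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $j$. If $j=0$, take $P=c$. Let $j\geq1$ and $c\neq0$. Let $C'$ be the constant of the proposition for $(j-1,a,\delta/4)$, and let $C_1$ be the constant of Lemma \ref{lem:cut} for $(j,a,\delta/4)$. Given $R$ and $\eps$, put $\eps'=\eps/(3\kappa C_1)$, and let $K'$ correspond to $R$ and $\eps'$ in the induction hypothesis.

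Apply Lemma \ref{lem:cut} with exponent $\delta/4$ and with
\[
  r_0=\Bigl\lceil\max\bigl\{a,\;R,\;K'(2j\norm c)^{\delta/4}/\eps'\bigr\}\Bigr\rceil .
\]
We obtain $c=\sum c_i$ with $r_i\leq K_1\norm c^{\delta/2}$, where $K_1$ does not depend on $c$. Put $z_i=\partial c_i$. Provided that $K\geq K_1$, we have
\begin{equation}\label{eq:budget}
  \sum_ir_i\norm{z_i}\leq C_1\mu .
\end{equation}

Since $z_i$ is a cycle, the induction hypothesis gives $z_i=P'_i+e'_i+\partial b'_i$, where $P'_i$ is a signed sum of at most $C'\norm{z_i}/R^{j-1}$ $(R,C')$-blocks,
\[
  \norm{e'_i}\leq\eps'\norm{z_i}
  \qquad\text{and}\qquad
  \norm{b'_i}\leq K'\norm{z_i}^{1+\delta/4}\leq\eps'r_i\norm{z_i}.
\]
The last inequality uses $\norm{z_i}\leq2j\norm c$ and the choice of $r_0$. As $r_i\geq R$, there is a multiple $\ell_i$ of $R$ in $[\kappa r_i,2\kappa r_i]$. Define
\[
  P_i=\Cone_{x_i,\ell_i}P'_i,
  \qquad
  e_i=\Cone_{x_i,\ell_i}e'_i+\gamma_{x_i,\ell_i}b'_i .
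\]
The chain $P'_i+e'_i$ is a cycle, and $\gamma_{x_i,\ell_i}$ fixes the support of $z_i$. By Lemma \ref{lem:cone},
\[
  \partial(P_i+e_i)=\gamma_{x_i,\ell_i}(P'_i+e'_i+\partial b'_i)=z_i .
\]

Put $\lambda=\kappa(C'+1)$. By \eqref{eq:coneblock}, $P_i$ is a signed sum of at most $2\kappa C'r_i\norm{z_i}/R^j$ $(R,\lambda)$-blocks. The chain $e_i$ has mesh at most $\lambda$, and $\norm{e_i}\leq3\kappa\eps'r_i\norm{z_i}$. Let $P=\sum P_i$ and $e=\sum e_i$. By \eqref{eq:budget}, $P$ is a signed sum of at most $2\kappa C'C_1\mu/R^j$ blocks, and $\norm e\leq\eps\mu$.

Finally, $c_i-P_i-e_i$ is a cycle of mesh at most $a+\lambda$, supported in $B(x_i,2\kappa^2r_i)$. Since $\norm{z_i}\leq2j\norm{c_i}$ and $3\kappa\eps'\leq1$, its norm is at most $C_2r_i\norm{c_i}$, where $C_2=1+2j(2\kappa C'+1)$. By Lemma \ref{lem:cone}, it bounds a chain $b_i$ of mesh at most $\kappa(a+\lambda+1)$ and norm at most $2\kappa^3C_2r_i^2\norm{c_i}$. Then $b=\sum b_i$ satisfies $c=P+e+\partial b$ and
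\[
  \norm b\leq2\kappa^3C_2K_1^2\norm c^{1+\delta}.
\]
So we may take $K=\max\{1,K_1,2\kappa^3C_2K_1^2\}$ and $C=\max\{2\kappa C'C_1,\kappa(a+\lambda+1)\}$. The latter depends neither on $R$ nor on $\eps$.
\end{proof}

\subsection{Topological Entropy}

Combining the deformation with Theorem \ref{thm:blocks}, we find that $\phi$ expands chains by at most a fixed multiple of $N(f)$, up to boundaries and to an error governed by the previous dimension.

\begin{proposition}\label{prop:tighten}
Let $j,a\geq1$ be integers, let $\delta\in(0,1)$, and suppose that $X$ is $(j-1)$-connected. There is a constant $A_3$ such that, for every continuous $f\colon Y\to Y$, there is $K_f$ with the following property. For every $j$-chain $c$ of mesh at most $a$, there is a $(j+1)$-chain $b$ with
\[
  \M(\phi c-\partial b)\leq A_3N(f)\norm c+K_f\norm c^\delta\norm{\partial c},
  \qquad
  \M(b)\leq K_f\norm c^{1+\delta}.
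\]
\end{proposition}

\begin{proof}
Let $C$ be given by Proposition \ref{prop:deform}, and let $A_2$ be given by Theorem \ref{thm:blocks} with $\lambda=C$. Neither depends on $f$. Given $f$, take $R$ from Theorem \ref{thm:blocks}. Let $L_0\geq1$ be a Lipschitz constant of $\phi$, and let $\eps=(L_0C)^{-j}$. With these $R$ and $\eps$, Proposition \ref{prop:deform} gives a constant $K$ and a decomposition $c=\sum_i\pm[u_i]+e+\partial b_0$.

For each $(R,C)$-block $u$, Theorem \ref{thm:blocks} provides a chain $w_u$ with $\partial w_u=\phi\,\partial[u]$ and $\M(w_u)\leq A_2N(f)R^j$. The cycle $\phi[u]-w_u$ bounds some chain $b_u$. There are finitely many $\Gamma$-orbits of $(R,C)$-blocks, and we may take $w_{gu}=\phi(g)w_u$ and $b_{gu}=\phi(g)b_u$. So $\M(b_u)\leq K_2$, where $K_2$ does not depend on $u$.

Put $b=\phi b_0+\sum\pm b_{u_i}$. Then $\phi c-\partial b=\sum\pm w_{u_i}+\phi e$ and, with $\mu$ as in Proposition \ref{prop:deform},
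\begin{align*}
  \M(\phi c-\partial b)&\leq CA_2N(f)\mu+(L_0C)^j\eps\mu\leq(CA_2+1)N(f)\mu,\\
  \M(b)&\leq(L_0C)^{j+1}K\norm c^{1+\delta}+K_2C\mu .
\end{align*}
Since $\mu\leq(1+2jK)\norm c^{1+\delta}$, the result holds with $A_3=CA_2+1$.
\end{proof}

We now iterate this estimate. Fix $k\geq1$, and take $S$ and $a=a_{k+1}$ from Lemma \ref{lem:subdivision}. For $j\leq k+1$, let $E_j\subset C_j(\Gamma)$ consist of the chains of mesh at most $a$. It is a finitely generated free $\Z\Gamma$-module containing the image of $S$. The chain map $F=S\phi$ is $\phi$-equivariant and preserves $E_j$.

\begin{proposition}\label{prop:growth}
Suppose that $X$ is $(k-1)$-connected and let $\delta\in(0,1)$. There is a constant $A$ such that, for every continuous $f\colon Y\to Y$, the following holds. There are $\phi^n$-equivariant chain maps $\Phi_n\colon E_j\to E_j$ and $\phi^{n+1}$-equivariant maps $\Psi_n\colon E_j\to E_{j+1}$, for $0\leq j\leq k$, such that
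\begin{equation}\label{eq:Phi}
  \Phi_0=\mathrm{id},
  \qquad
  \Phi_{n+1}=F\Phi_n-\partial\Psi_n-\Psi_n\partial,
\end{equation}
and whose operator norms satisfy
\[
  \limsup_{n\to\infty}\frac1n\log\norm{\Phi_n}\leq(1-\delta)^{-k}\log\bigl(AN(f)+1\bigr).
\]
\end{proposition}

\begin{proof}
Write $N=N(f)$. Applying $S$ to the chains in Proposition \ref{prop:tighten}, we find $A$, independent of $f$, and $K$, depending on $f$, such that for $1\leq j\leq k$ and $c\in E_j$ there is $b(c)\in E_{j+1}$ with
\begin{equation}\label{eq:step}
  \norm{Fc-\partial b(c)}\leq AN\norm c+K\norm c^\delta\norm{\partial c},
  \qquad
  \norm{b(c)}\leq K\norm c^{1+\delta}.
\end{equation}

Suppose that $\Phi_n$ has been defined. Put $\Psi_n=0$ in degree zero. For each nondegenerate cube $\sigma\in E_j$ with base $1$, where $1\leq j\leq k$, put $\Psi_n\sigma=b(\Phi_n\sigma)$, and extend $\phi^{n+1}$-equivariantly. Then \eqref{eq:Phi} defines a $\phi^{n+1}$-equivariant map $\Phi_{n+1}$ which commutes with $\partial$.

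Let $m_j(n)$ be the largest of $1$ and the numbers $\norm{\Phi_n\sigma}$, where $\sigma$ runs over the cubes of $E_j$. Since $\Phi_n=\phi^n$ in degree zero, $m_0(n)=1$. For a $j$-cube $\sigma$ with $j\geq1$, we have
\[
  \norm{\partial\Phi_n\sigma}\leq2j\,m_{j-1}(n),
  \qquad
  \norm{\Psi_n\partial\sigma}\leq2jK\,m_{j-1}(n)^{1+\delta}.
\]
Together with \eqref{eq:Phi} and \eqref{eq:step}, this gives
\[
  m_j(n+1)\leq AN\,m_j(n)+2jK\,m_j(n)^\delta m_{j-1}(n)+2jK\,m_{j-1}(n)^{1+\delta}.
\]
We apply the inequality $x^\delta y\leq x+y^{1/(1-\delta)}$ with $x=m_j(n)$ and $y=2jK\,m_{j-1}(n)$. As $1+\delta\leq1/(1-\delta)$, we obtain
\[
  m_j(n+1)\leq(AN+1)\,m_j(n)+K_3\,m_{j-1}(n)^{1/(1-\delta)},
\]
where $K_3$ does not depend on $n$. Hence the growth rates $g_j=\limsup\frac1n\log m_j(n)$ satisfy
\[
  g_0=0,
  \qquad
  g_j\leq\max\Bigl\{\log(AN+1),\;\frac{g_{j-1}}{1-\delta}\Bigr\},
\]
and the result follows by induction on $j$.
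\end{proof}

\begin{theorem}\label{thm:main}
Let $Y$ be a compact, connected, locally contractible metrizable space with combable fundamental group $\Gamma$. Let $k\geq1$, and suppose that $\pi_i(Y)=0$ for $2\leq i<k$. Then $H_k(\Gamma;\R)$ is finite dimensional, and every continuous map $f\colon Y\to Y$ satisfies
\[
  h(f)\geq\log\spr\bigl(\phi_*\colon H_k(\Gamma;\R)\to H_k(\Gamma;\R)\bigr).
\]
\end{theorem}

\begin{proof}
The hypothesis says that $X$ is $(k-1)$-connected. The complex $\R\otimes_{\Z\Gamma}C_*(\Gamma)$ computes $H_*(\Gamma;\R)$. On this homology $S$ induces the identity, so $F$ induces $\phi_*$. It also follows that every class in $H_k(\Gamma;\R)$ is represented by a cycle in the finite dimensional space $\R\otimes_{\Z\Gamma}E_k$. We give this space the $\ell^1$ norm, and $H_k(\Gamma;\R)$ the quotient norm of its subspace of cycles.

The maps $\Phi_n$ and $\Psi_n$ descend to the spaces $\R\otimes_{\Z\Gamma}E_j$, and their norms do not increase. If $z$ is a $k$-cycle there, then $\Phi_{n+1}z=F\Phi_nz-\partial\Psi_nz$. So $\Phi_nz$ represents $\phi_*^n[z]$, and $\norm{\phi_*^n}\leq\norm{\Phi_n}$. By Proposition \ref{prop:growth},
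\[
  \log\spr(\phi_*)\leq(1-\delta)^{-k}\log\bigl(AN(f)+1\bigr).
\]
Since $A$ does not depend on the map, we may apply this to $f^m$ and get
\[
  \log\spr(\phi_*)\leq(1-\delta)^{-k}\,\frac1m\log\bigl(AN(f^m)+1\bigr).
\]
Letting $m\to\infty$, Lemma \ref{lem:entropy} gives $\log\spr(\phi_*)\leq(1-\delta)^{-k}h(f)$. It remains to let $\delta\to0$.
\end{proof}

For $k\leq2$ the condition on the homotopy groups is empty. When it holds for every $k$, we obtain the entropy conjecture.

\begin{corollary}\label{cor:aspherical}
Let $Y$ be a compact, connected, locally contractible metrizable space. If $Y$ is aspherical and $\pi_1Y$ is combable, then \eqref{eq:EC} holds for every continuous map $f\colon Y\to Y$.
\end{corollary}

\begin{proof}
The singular chain complex of $X$ is a free resolution of $\Z$ over $\Z\Gamma$, on which $\widetilde f$ acts $\phi$-equivariantly. So $H_j(Y;\R)\cong H_j(\Gamma;\R)$, and $f_*$ corresponds to $\phi_*$. The case $j=0$ is trivial, and the others follow from Theorem \ref{thm:main}.
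\end{proof}

Proposition \ref{prop:growth} bounds chain maps in the universal cover, so it also controls fixed point indices. For a self-map $f$ of a finite connected simplicial complex, let $\mathcal L(f)$ be the sum of the absolute values of the indices of its Nielsen fixed point classes. The growth rate of $\mathcal L(f^n)$ is the asymptotic absolute Lefschetz number of Jiang \cite{jiang}. Ivanov's inequality \cite{ivanov} bounds by $h(f)$ only the exponential growth of the number of classes with nonzero index.

We use the Reidemeister trace formula (see \cite{husseini}). Take the chain map induced on the cellular complex $D_*$ of $X$ by a lifted cellular approximation of $f$, and form the alternating sum of its traces over $\Z\Gamma$. The image of this sum in the free abelian group on the $\phi$-twisted conjugacy classes is invariant under $\phi$-equivariant chain homotopy. Its nonzero coefficients are the nonzero indices of the fixed point classes.

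\begin{corollary}\label{cor:index}
Let $Y$ be a finite aspherical simplicial complex with combable fundamental group. Then every continuous map $f\colon Y\to Y$ satisfies
\[
  \limsup_{n\to\infty}\frac1n\log\mathcal L(f^n)\leq h(f).
\]
\end{corollary}

\begin{proof}
Take $k\geq\dim Y$. Choose augmentation-preserving equivariant chain maps $\iota\colon D_*\to C_*(\Gamma)$ and $\iota'\colon C_*(\Gamma)\to D_*$. The maps $S\iota$ and $\iota'|_{E_j}$ are bounded, since their domains are finitely generated. Fix $m$ and $\delta$, and let $\Phi_q$ be the maps given by Proposition \ref{prop:growth} for $f^m$.

If $n=mq+r$ with $0\leq r<m$, then $\iota'\Phi_qF^rS\iota$ is an augmentation-preserving $\phi^n$-equivariant chain self-map of the resolution $D_*$. So it can be used in the trace formula for $f^n$. Therefore $\mathcal L(f^n)\leq K_4\norm{\Phi_q}$, with $K_4$ independent of $n$, and
\[
  \limsup_{n\to\infty}\frac1n\log\mathcal L(f^n)\leq(1-\delta)^{-k}\,\frac1m\log\bigl(AN(f^m)+1\bigr).
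\]
We conclude by letting $m\to\infty$ and then $\delta\to0$.
\end{proof}


\section{The Nonpositively Curved Case}\label{sec:npc}

\subsection{Combability}

It is well known that geodesics provide combings in nonpositive curvature. We recall the argument in a form which also covers manifolds without focal points.

\begin{lemma}\label{lem:npc}
Let $Y$ be a compact, locally CAT(0) geodesic space, or a closed connected Riemannian manifold without focal points. Then $Y$ is aspherical and $\pi_1Y$ is combable.
\end{lemma}

\begin{proof}
In the first case $X$ is CAT(0) \cite[II.4.1]{bh}, and in the second case $\exp_o$ is a diffeomorphism. In both, $X$ is contractible and each $x\in X$ is joined to $o$ by a unique geodesic. Let $\chi_t(x)$ be the point of this geodesic at distance $\min\{t,d_X(o,x)\}$ from $o$.

The map $\chi_t$ is $1$-Lipschitz. In the CAT(0) case, it is the projection onto the convex ball $B(o,t)$ \cite[II.2.4]{bh}. Without focal points, a Jacobi field vanishing at $o$ has nondecreasing norm, so the differential of $\chi_t$ has norm at most one outside this ball, by Gauss's lemma. Thus
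\[
  d_X\bigl(\chi_t(x),\chi_{t'}(x')\bigr)\leq d_X(x,x')+|t-t'| .
\]

Put $\gamma(y,0)=1$, and $\gamma(y,t)=y$ when $t\geq\max\{1,d_X(o,yo)\}$. Otherwise, let $\gamma(y,t)$ be any $g\in\Gamma$ with $d_X(go,\chi_t(yo))\leq\diam Y$. This last inequality then holds in all three cases. By \eqref{eq:qi},
\[
  d\bigl(\gamma(y,t),\gamma(y',t')\bigr)\leq c_0\bigl(c_0\,d(y,y')+|t-t'|+2\diam Y\bigr)+c_0 .
\]
Unless $(y,t)=(y',t')$, we have $d(y,y')+|t-t'|\geq1$, so the additive constants can be absorbed. Hence Definition \ref{def:combing} is satisfied for large $\kappa$.
\end{proof}

\subsection{Topological Entropy}

We can now state the result announced in the title.

\begin{theorem}\label{thm:npc}
Let $Y$ be a closed connected Riemannian manifold of nonpositive sectional curvature. Then every continuous map $f\colon Y\to Y$ satisfies
\[
  h(f)\geq\log\spr\bigl(f_*\colon H_j(Y;\R)\to H_j(Y;\R)\bigr)
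  \qquad\text{for all } j .
\]
The same holds if $Y$ is a closed connected manifold without focal points, or a compact, locally CAT(0) geodesic space.
\end{theorem}

\begin{proof}
A manifold of nonpositive curvature is locally CAT(0), and all these spaces are locally contractible. So Lemma \ref{lem:npc} and Corollary \ref{cor:aspherical} apply.
\end{proof}

In particular, $h(f)\geq\log|\deg f|$ for every continuous self-map of a closed orientable manifold of nonpositive curvature. The theorem is sharp, since for linear endomorphisms of tori equality holds for some $j$.


\section{Remarks on the General Case}\label{sec:general}

The connectivity hypothesis of Theorem \ref{thm:main} cannot be weakened by one degree. For $k\geq3$, let $Y$ be the union of the $k$ coordinate subtori of codimension one in $\R^k/\Z^k$, and let $f$ be the multiplication by $2$. Then $Y$ is the $(k-1)$-skeleton of the torus, so $\Gamma=\Z^k$ and $\pi_i(Y)=0$ for $2\leq i<k-1$. We have $h(f)=(k-1)\log2$, whereas $\phi_*$ acts on $H_k(\Gamma;\R)$ as the multiplication by $2^k$. Nor can $H_k(\Gamma;\R)$ be replaced by $H_k(Y;\R)$ in that theorem, as the map of the sphere in the introduction shows for $k=2$.

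We make no claim about Katok's conjecture when the fundamental group is not combable. In particular, our result does not contain the nilpotent case of \cite{mp1,mp2}. A combing as in Definition \ref{def:combing} gives a quadratic bound for the Dehn function, and this bound fails for the three-dimensional Heisenberg group (see \cite{epstein}). However, Theorem \ref{thm:blocks} uses no combing. So \eqref{eq:EC} holds for all continuous self-maps of any finite aspherical complex whose fundamental group satisfies the conclusions of Lemma \ref{lem:subdivision} and Proposition \ref{prop:deform}. These are two properties of the group alone, in which the map plays no role.


\end{document}
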